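\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\kk}{\mathbf k}
\newcommand{\ee}{\mathbf e}
\newcommand{\qq}{\mathbf q}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Global Stability of Stratified Monotone Shear Flows in Two-Dimensional Ideal Magnetohydrodynamics}
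\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that spectrally stable, analytic, monotone shear flows of a stratified ideal fluid in a uniform parallel magnetic field are globally nonlinearly stable under small analytic perturbations which keep the field and the density frozen in. A sufficiently strong field makes every such flow spectrally stable, whatever its inflection points and the sign of its stratification.
\end{abstract}

\section{Introduction}

This article is concerned with the long time behavior of an inviscid, perfectly conducting fluid under gravity. In the Boussinesq approximation, the velocity $u$, the magnetic field $B$ and the density $\rho$ satisfy
\begin{equation}\label{MHD}
\begin{cases}
\pa_tu+u\cdot\nabla u+\nabla q=B\cdot\nabla B-\rho\,\ee_2,\qquad \nabla\cdot u=\nabla\cdot B=0,\\
\pa_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad \pa_t\rho+u\cdot\nabla\rho=0,
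\end{cases}
\end{equation}
where $(x,y)\in\mathbb T\times\mathbb R$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. For constant $\rho$ these are the equations of ideal magnetohydrodynamics (MHD). We study the steady states
\begin{equation}\label{steady}
u=(V_0(y),0),\qquad B=(\alpha,0),\qquad \rho=\rho_0(y),\qquad V_0'>0,\quad\alpha\neq0.
\end{equation}
Linear theory has long predicted that a parallel field can suppress the Kelvin--Helmholtz and Rayleigh--Taylor instabilities \cite{Ch}. We prove that it does so for the nonlinear equations and for all time. No smallness is imposed on $V_0''$ or on $\rho_0'$.

Let us recall what is known. For the Euler equations, Bedrossian and Masmoudi \cite{BM} proved the asymptotic stability of the Couette flow $V_0=y$ in Gevrey classes, following the work of Mouhot and Villani \cite{MV} on Landau damping. Deng and Masmoudi \cite{DM} showed that such regularity is needed. General monotone flows are a separate problem, because the linearized operator then contains a large nonlocal term and may be unstable. It was solved in a channel, under a spectral condition, by Ionescu and Jia \cite{IJ} and by Masmoudi and Zhao \cite{MZ}. In the presence of gravity less is known. Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCD} followed perturbations of size $\eps$ of the stably stratified Couette flow up to times of order $\eps^{-2}$.

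For ideal MHD without shear, global stability of a uniform field in the whole space goes back to Bardos, Sulem and Sulem \cite{BSS}. It depends on the two families of Alfv\'en waves moving apart, which they never do on $\mathbb T\times\mathbb R$. With shear, the linearized equations were studied by Liu, Masmoudi, Zhai and Zhao \cite{LMZZ} for strong sheared fields, and recently by Li \cite{Li} for monotone flows. The closest nonlinear result is due to Knobel \cite{Kn}. He controlled Gevrey perturbations of the unstratified Couette flow in a uniform field up to times of order $\eps^{-1}$, and showed that the vorticity and the current grow linearly. To our knowledge, global nonlinear stability has remained open in both of the following cases:
\begin{itemize}
\item monotone shear flows of ideal MHD which are far from the Couette flow;
\item stratified shear flows in a parallel field, even when $V_0$ and $\rho_0$ are affine.
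\end{itemize}
We treat both. Our perturbations are analytic. The velocity perturbation is arbitrary, while the field and the density are perturbed by an arbitrary small incompressible displacement of the fluid. These two restrictions are stronger than those in \cite{Kn}, and we do not remove them.

Our starting point is the idea by which Lei \cite{Lei} proved global existence for two-dimensional incompressible elastodynamics. In Lagrangian coordinates his system reads $(\nabla X)^\top\Box X+\nabla q=0$, $\det\nabla X=1$, with a constant coefficient wave operator. Every term in the curl of the first equation contains $\Box X$. Applying $\Box$ to the constraint shows that the pressure is better than it appears. Lei calls this structure the strong null condition. System \eqref{MHD} has the same form, up to a buoyancy term, with the wave operator along the field lines. This operator gives no decay at all. But near a shear flow, the curl equation and the constraint each yield a factor $t^{-1}$. The force on a field line turns out to be $O(t^{-2})$, and its average $O(t^{-3})$. Thus the field lines become free strings.

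This calculation loses derivatives, and we use it only to build a very accurate approximate solution on each interval $[T,2T]$. The error is written as a displacement, as in Frieman and Rotenberg \cite{FR}. Its pressure is estimated by applying $\Box$ to the constraint once more. For the energy estimate we use the sheared coordinates of \cite{BM} and a ghost weight in the sense of Alinhac \cite{Al}, placed in frequency space as in \cite{BM}. As in \cite{IJ}, the weight varies slowly, so that it almost commutes with the large coefficients. The energy estimate then closes except on a bounded region of frequencies. There we use the spectral condition, through Landau's deformation of the contour.

We also mention two related results with dissipation. Zhao and Zi \cite{ZZ} proved asymptotic stability of the Couette flow in a strong field for perturbations smaller than the resistivity. Cai, Han and Zhao \cite{CHZ} used Lagrangian coordinates to treat a sheared field in a viscous fluid. The results of this kind do not apply to \eqref{MHD}.

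The paper is arranged as follows. In Section \ref{Eq} we derive the Lagrangian equations, state the results, and reduce the main theorem to a statement on one dyadic time interval. Section \ref{Pre} contains the function spaces and the weights. The approximate solution is built in Section \ref{App}. Sections \ref{Press}--\ref{Res} prove the estimate for the linearized equations, and Section \ref{Non} completes the argument. Strong fields are treated in Appendix A.

\section{The Equations and Their Basic Properties}\label{Eq}

Put $\Gamma=-\rho_0'$. We assume throughout that for some constants $n_\infty,\gamma_\infty$ and some $\sigma>0$,
\begin{equation}\tag{H}
\inf V_0'>0,\qquad e^{\sigma|D|}(V_0'-n_\infty),\quad e^{\sigma|D|}(\Gamma-\gamma_\infty)\in L^2(\mathbb R).
\end{equation}
Examples are $V_0=y+c_1\tanh(c_2y)$ with any $c_1,c_2\ge0$, and $\rho_0=c_3y+c_4\tanh y$ with any real $c_3,c_4$. Let
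$$n_0=V_0'\circ V_0^{-1},\qquad\gamma_0=\Gamma\circ V_0^{-1}.$$
The maps $V_0^{\pm1}$ are holomorphic and bi-Lipschitz on a thin strip. So composition with them preserves the class of functions which are holomorphic and square integrable on some strip. We may therefore fix $\sigma_0>0$ such that $e^{2\sigma_0|D|}$ maps $n_0^{\pm1}-n_\infty^{\pm1}$ and $\gamma_0-\gamma_\infty$ to $L^2$, and such that $\operatorname{Re}n_0(v)$ has a positive lower bound for $|\operatorname{Im}v|\le\sigma_0$.

In the variable $v=V_0(y)$, a normal mode with vertical displacement $\phi(v)e^{ik(x-ct)}$ satisfies
\begin{equation}\label{ODE}
(n_0\mathcal A\phi')'-\frac{k^2\mathcal A}{n_0}\phi+\frac{\gamma_0}{n_0}\phi=0,\qquad\mathcal A=(v-c)^2-\alpha^2 .
\end{equation}
If $\operatorname{Im}c\ge0$, this equation is regular in the strip $-\sigma_0<\operatorname{Im}v<0$. When it is solved for $\phi''$, its coefficients are bounded for large $|\operatorname{Re}v|$. Integrating it vertically, we see that a solution which is in $H^1$ on one horizontal line of the strip is in $H^1$ on all of them. Our spectral condition is the following.
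\begin{itemize}
\item[(S)] For every integer $k\ge1$ and every $c$ with $\operatorname{Im}c\ge0$, equation \eqref{ODE} has no nonzero solution in $H^1$ on these lines. The same is true with $(n_0,\gamma_0)$ replaced by $(n_\infty,\gamma_\infty)$.
\end{itemize}
For $\operatorname{Im}c>0$ the line can be moved to the real axis, and (S) says that there is no growing mode. For real $c$ it excludes neutral modes, defined by Landau's rule.

The initial data are given by a divergence free field $u_0$ and an area preserving map $X_0=\mathrm{id}+Y_0$ of the labels $(s,a)\in\mathbb T\times\mathbb R$:
\begin{equation}\label{data}
u|_{t=0}=(V_0,0)+u_0,\qquad B|_{t=0}\circ X_0=\alpha\pa_sX_0,\qquad\rho|_{t=0}\circ X_0=\rho_0(a).
\end{equation}
The choice $Y_0=0$ perturbs only the velocity. Let $X(t,s,a)$ be the flow of $u$ with $X(0)=X_0$. Then $B\circ X=\alpha X_s$ and $\rho\circ X=\rho_0(a)$ for all $t$. With $\Box=\pa_t^2-\alpha^2\pa_s^2$, system \eqref{MHD} becomes
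\begin{equation}\label{Lag}
(\nabla X)^\top\big(\Box X+\rho_0(a)\ee_2\big)+\nabla q=0,\qquad\det\nabla X=1 .
\end{equation}
The letter $q$ will denote various functions which are periodic in the horizontal variable.

Let $\overline\phi$ be the average of $\phi$ in $s$, and $\widetilde\phi=\phi-\overline\phi$. Let $\pa_s^{-1}\phi$ be the primitive of $\widetilde\phi$ with zero average, and $\{\phi,\varphi\}=\phi_s\varphi_a-\phi_a\varphi_s$. Consider any map
\begin{equation}\label{ansatz}
X=\big(s+tV(a)+Y,\ a+h\big),
\end{equation}
and put $m=V'$, $f=\Box Y$, $g=\Box h$. Define
\begin{gather}
\cK\phi=\overline{Y_s\phi}-\frac1{tm}\pa_s^{-1}\big(\phi_a+\{Y,\phi\}\big),\qquad
\cS g=t\,\overline{h_sg}+\frac1m\pa_s^{-1}\big(g_s-\{h,g\}\big),\nonumber\\
\cE_1=(I+\cK)h-\frac{\widetilde Y}{tm},\qquad
\cE_2=(I+\cK)f+\frac{\cS g}t+\frac{\Gamma\widetilde h}{tm}.\label{E12}
\end{gather}
We have $\det\nabla X-1=Y_s+h_a+\{Y,h\}-tmh_s$ and $\overline{\{Y,h\}}=\pa_a\overline{Y_sh}$. Hence
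\begin{equation}\label{det}
\det\nabla X-1=\pa_a\overline{\cE_1}-\pa_s(tm\cE_1).
\end{equation}
Up to a gradient, $(\nabla X)^\top(\Box X+\rho_0\ee_2)$ has the components
$$\Omega_1=(1+Y_s)f+h_sg,\qquad\Omega_2=(tm+Y_a)f+(1+h_a)g+\Gamma h.$$
Its curl is $tmf_s-f_a-\{Y,f\}+g_s-\{h,g\}+\Gamma h_s$. Therefore $\cE_2=\overline{\Omega_1}+(tm)^{-1}\pa_s^{-1}(\pa_s\Omega_2-\pa_a\Omega_1)$. Subtracting the gradient of $\pa_s^{-1}\Omega_1+\int_0^a\overline{\Omega_2}$, we obtain
\begin{equation}\label{mom}
(\nabla X)^\top(\Box X+\rho_0\ee_2)+\nabla q=\big(\overline{\cE_2},\ tm\widetilde{\cE_2}\big).
\end{equation}
So we have to solve $\cE_1=\cE_2=0$. We will use twice the cancellation
\begin{equation}\label{cancel}
t\cK\phi=-m^{-1}\pa_s^{-1}\big(\phi_a+\{Y,\phi\}\big)\qquad\text{if }\phi=c(a)\widetilde Y ,
\end{equation}
which holds because $Y_s\widetilde Y$ has zero average.

We can now state the results.

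\begin{thm}\label{main}
Let $\alpha\ne0$, assume {\rm(H)} and {\rm(S)}, and let $\sigma>0$. There is $\eps_0>0$ such that, if
$$\|e^{\sigma|D|}Y_0\|_{L^2}+\|e^{\sigma|D|}u_0\|_{L^2}\le\eps\le\eps_0,$$
then \eqref{MHD}, \eqref{data} has a global smooth solution. It is unique among the solutions which differ from \eqref{steady} by an element of $C_tH^3$. There are functions $V_\infty(y)$ and $f_\pm(x,y)$, the latter with zero average in $x$, such that $\|V_\infty-V_0\|_{H^j}+\|f_\pm\|_{H^j}\le C_j\eps$ and
\begin{equation}\label{asym}
\big\|(u^1\pm B^1)^\sharp-V_\infty\mp\alpha-f_\pm(x\pm\alpha t,y)\big\|_{H^j}
+\big\|(u^2,B^2,\rho-\rho_0)^\sharp\big\|_{H^j}\le\frac{C_j\eps}{1+t}
\end{equation}
for all $j\ge0$ and $t\ge0$. Here $\phi^\sharp(t,x,y)=\phi(t,x+tV_\infty(y),y)$.
\end{thm}

\begin{thm}\label{strong}
For every pair $(V_0,\rho_0)$ satisfying {\rm(H)} there is $\alpha_0$ such that {\rm(S)}, and hence the conclusion of Theorem \ref{main}, holds whenever $|\alpha|\ge\alpha_0$.
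\end{thm}

\begin{rem}
By \eqref{asym}, the perturbation of $\operatorname{curl}(u\pm B)$ has $L^2$ norm $t\|V_\infty'\pa_xf_\pm\|_{L^2}+O(\eps)$. So the vorticity and the current never grow faster than linearly. Some restriction such as \eqref{data} is needed for \eqref{asym}, since \eqref{steady} remains steady when $\alpha$ and $\rho_0$ are replaced by arbitrary functions of $y$.
\end{rem}

Fourier transforms of functions of the labels are always taken in the variables $(s,v)$, $v=V_0(a)$. Thus $\pa_a=n_0\pa_v$. The frequency is $\kk=(k,\eta)\in\mathbb Z\times\mathbb R$. On the interval $[T,2T]$ we use
$$\|\phi\|_\beta=\big\|\langle\kk\rangle^3e^{\beta\omega(\kk)}\widehat\phi\big\|_{L^2},\qquad\omega=\lambda|\kk|+|\kk|^{2/3},\qquad\lambda=T^{-\delta_0},\qquad0<\beta\le2 .$$
The absolute constant $\delta_0\le1/16$ is fixed in Section \ref{App}, and $\delta$ is defined by $1-6\delta=2^{-\delta_0}$. Implicit constants may depend on $\alpha,V_0,\rho_0$. They do not depend on $T$, on $\eps$, or on the large parameter $M$ introduced below. We choose first $M$, then $T_0$, and then $\eps$.

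Cauchy data at time $T$ can be written in a unique way as
\begin{equation}\label{Cauchy}
X=\big(s+T(V_0+U_*)+Y_*,\ a+h_*\big),\qquad X_t=\big(V_0+U_*+\dot Y_*,\ \dot h_*\big),
\end{equation}
where $U_*=U_*(a)$ and $\dot Y_*$ has zero average. We call them \emph{admissible of size $\eps$} if they satisfy $\det\nabla X=1$, $\pa_t\det\nabla X=0$, and
\begin{equation}\label{size}
\|U_*\|_1+\|\pa_vU_*\|_1+\|\overline{Y_*}\|_1+\sum_\pm\|\dot Y_*\pm\alpha\pa_sY_*\|_1\le\eps,\qquad\|h_*\|_1+\|\dot h_*\|_1\le\eps .
\end{equation}

\begin{prop}\label{step}
There are $T_0$ and $\eps_1>0$ with the following property. If $T\ge T_0$ and the data at time $T$ are admissible of size $\eps\le\eps_1$, then \eqref{Lag} has a solution on $[T,2T]$. Its data at time $2T$ are admissible of size $(1+CT^{-1/2})\eps$. Moreover, $(X,X_t)$ differs by $O(\eps T^{-4})$ from a map \eqref{ansatz} and its time derivative, where
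\begin{gather*}
V-V_0,\ Y,\ Y_t=O(\eps),\qquad h,\ h_t=O(\eps T^{-1}),\qquad f=O(\eps T^{-2}),\qquad\overline f=O(\eps T^{-3}),\\
\overline{Y_t}(T)=0,\qquad X^1-tV(X^2)=s+\overline Y+O(\eps T^{-1}).
\end{gather*}
These bounds hold in every $H^j$.
\end{prop}

Let us deduce Theorem \ref{main}. By Lemma \ref{finite} below, the solution exists up to time $T_0$, and its data there are admissible of size $C(T_0)\eps$. Since $\prod_i(1+C(2^iT_0)^{-1/2})<\infty$, the proposition applies on all the intervals $[2^iT_0,2^{i+1}T_0]$. The Eulerian perturbations so obtained are continuous in time with values in every $H^j$, hence smooth by \eqref{MHD}. Uniqueness follows from the usual $L^2$ estimate for the difference of two solutions.

Write $\Xi=X^1-s$ and consider
$$\overline{\Xi_t},\qquad\overline\Xi-t\overline{\Xi_t},\qquad(\widetilde\Xi_t\pm\alpha\widetilde\Xi_s)(t,s\mp\alpha t,a).$$
On $[T,2T]$ these agree, up to $O(\eps T^{-3})$, with functions whose time derivatives are $\overline f$, $-t\overline f$ and a translate of $\widetilde f$. Summing over dyadic intervals, we see that they have limits $V_\infty$, $S_\infty$ and $Z_\pm$. The rates are $\eps t^{-2}$, $\eps t^{-1}$ and $\eps t^{-1}$. In particular $V-V_\infty=O(\eps T^{-2})$ and $\overline Y-S_\infty=O(\eps T^{-1})$. So, up to errors $O(\eps/t)$,
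$$\big(X^1-tV_\infty(X^2),X^2\big)=(s+S_\infty(a),a),\qquad(u\pm B)\circ X=\big(V_\infty(a)\pm\alpha+Z_\pm(s\pm\alpha t,a),\,0\big).$$
Together with $\rho\circ X=\rho_0(a)$, this gives \eqref{asym} with $f_\pm(x,y)=Z_\pm(x-S_\infty(y),y)$. It remains to prove Proposition \ref{step}.

\section{Preliminaries}\label{Pre}

We begin with the calculus of the norms $\|\cdot\|_\beta$. For large $T$, the functions $n_0^{\pm1}$ and $\gamma_0$ are bounded in $\|\cdot\|_2$ after subtraction of their limits.

\begin{lem}\label{calc}
Let $\beta'<\beta$. Uniformly in $0\le\lambda\le1$,
$$\|\phi\varphi\|_\beta\lesssim\|\phi\|_\beta\|\varphi\|_\beta,\qquad\|\nabla\phi\|_{\beta'}\le C_{\beta-\beta'}\|\phi\|_\beta .$$
If $w$ is a real vector field and $\|w\|_\beta$ is small in terms of $\beta-\beta'$, then $\|\phi\circ(\mathrm{id}+w)^{\pm1}\|_{\beta'}\lesssim\|\phi\|_\beta$.
\end{lem}

\begin{proof}
The first two bounds hold because $\omega$ is subadditive and $\omega\ge|\kk|^{2/3}$. For the last one we use a standard commutator estimate, as in \cite{LO}. Let $E=\langle\kk\rangle^3e^{\beta\omega}$ and $\mathbf l=\kk-\kk'$. Then
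$$|E(\kk)-E(\kk')|\,|\kk'|\lesssim\begin{cases}|\mathbf l|e^{\beta\omega(\mathbf l)}(1+\omega(\kk'))E(\kk'),&|\mathbf l|\le|\kk'|/2,\\ E(\mathbf l)\,|\kk'|e^{\beta\omega(\kk')},&|\mathbf l|>|\kk'|/2.\end{cases}$$
By Young's inequality and an integration by parts,
$$|\langle E(w\cdot\nabla\phi),E\phi\rangle|\lesssim\|w\|_\beta\|(1+\omega)^{1/2}\phi\|_\beta^2.$$
For $0\le\varsigma\le1$, both $\phi_\varsigma=\phi\circ(\mathrm{id}+\varsigma w)^{-1}$ and $w_\varsigma=w\circ(\mathrm{id}+\varsigma w)^{-1}$ are annihilated by $\pa_\varsigma+w_\varsigma\cdot\nabla$. Let the index of the norm decrease linearly from $\beta$ to $\beta'$. In the energy estimate, this decrease absorbs the term containing $\omega$. So $w_\varsigma$ stays small, and then $\phi_\varsigma$ stays bounded. The calculation is justified by first replacing $\omega$ with $\min(\omega,j)$ and letting $j\to\infty$. Finally, $\mathrm{id}+w=(\mathrm{id}-w_1)^{-1}$, so a second application gives the other sign.
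\end{proof}

We identify a positive function of $\kk$ with the corresponding Fourier multiplier, and call it a weight. The following consequence of the Lax--Milgram lemma will be used several times.
\begin{itemize}
\item[(E)] Let $G\ge c>0$ be a bounded symmetric matrix function, $W$ a weight with $\|WGW^{-1}-G\|_{L^2\to L^2}\le c/2$, and $P$ a multiplier whose symbol is an orthogonal projection. Then $PG$ is invertible on the range of $P$ in the norm $\|W\cdot\|_{L^2}$, and its inverse is bounded by $2/c$.
\end{itemize}
For $G=\diag(n_0,1/n_0)^{\pm1}$, Young's inequality shows that the hypothesis holds whenever $|\nabla\log W|\le\sigma_1$, where $\sigma_1\in(0,\sigma_0)$ is small and fixed.

\begin{lem}\label{finite}
Let $T_0$ be large in terms of $\sigma$, and $\eps$ small in terms of $T_0$. Then the solution in Theorem \ref{main} exists on $[0,T_0]$. On this interval, $X-(s+tV_0,a)$ and its time derivative are bounded by $C(T_0)\eps$ in $\|\cdot\|_{3/2}$, with $\lambda=T_0^{-\delta_0}$.
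\end{lem}

\begin{proof}
Let $w_\pm=u\pm B-(V_0\pm\alpha)\ee_1$, $w=(w_++w_-)/2$ and $\varrho=\rho-\rho_0$. In the coordinates $z=x-tV_0(y)$, $v=V_0(y)$ we have
\begin{gather*}
(\pa_t\mp\alpha\pa_z)w_\pm=-V_0'w_\mp^2\ee_1-\varrho\ee_2-w_\mp\cdot\nabla w_\pm-\nabla q,\qquad\pa_t\varrho=\Gamma w^2-w\cdot\nabla\varrho,\\
\nabla q=-\nabla\Delta^{-1}\nabla\cdot\big(2V_0'w^2\ee_1+\varrho\ee_2+w_-\cdot\nabla w_+\big).
\end{gather*}
Here superscripts denote components, and $\nabla=(\pa_z,n_0(\pa_v-t\pa_z))$. The difference $L=(s,V_0(a))-(z,v)$ satisfies $\pa_tL+w\cdot\nabla L=-w\cdot\nabla(z,v)$.

Use the norm with weight $(K^2+|\kk|^2)^{3/2}e^{\sigma(t)|\kk|}$, where $K$ is large and $\sigma(t)$ decreases linearly from $2\sigma_2$ to $\sigma_2$. The small constant $\sigma_2$ is independent of $T_0$. By (E), the operator $\nabla\Delta^{-1}\nabla\cdot$ is bounded in this norm. So $\mathbf w=(w_\pm,\varrho,L)$ satisfies
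$$\frac d{dt}\|\mathbf w\|^2+\frac{2\sigma_2}{T_0}\big\||\kk|^{1/2}\mathbf w\big\|^2\le C(T_0)\Big(\|\mathbf w\|^2+\|\mathbf w\|\,\big\|\langle\kk\rangle^{1/2}\mathbf w\big\|^2\Big).$$
This is the usual Cauchy--Kovalevskaya estimate. Applied to Galerkin approximations, it gives a solution with $\|\mathbf w\|\le C(T_0)\eps$. For large $T_0$ this norm controls $\|\cdot\|_2$. We conclude by inverting $\mathrm{id}+L$ with Lemma \ref{calc} and using $X_t=u\circ X$.
\end{proof}

We next define the ghost weight. Let $M$ be large, $T$ large in terms of $M$, and $T\le t\le2T$. Put
\begin{gather*}
r=(M^2+|\kk|^2)^{1/2},\qquad\kappa=\frac rt,\qquad d=d(\kappa)=(M^2+T^2\sin^2\pi\kappa)^{1/2},\\
\ell=d^{-1/2}+\delta\lambda,\qquad\mu=\kappa\ell,\qquad\chi=\frac\mu{1+\mu},\qquad\nu=1-\chi+\ell .
\end{gather*}
The frequencies $\eta=kt$ are the ones which the shear does not mix at time $t$, and $d$ measures the distance from $r$ to $t\mathbb Z$. Let
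$$\bar d=\int_0^1d(\kappa)^{-1/2}\,d\kappa,\qquad\Phi(\kappa)=\int_0^\kappa\big(d(\kappa')^{-1/2}-\bar d\big)\,d\kappa'.$$
The function $\Phi$ has period one. Since $d^{-1/2}\le(T|\sin\pi\kappa|)^{-1/2}$, there is an absolute constant $C_1$ such that
\begin{equation}\label{Holder}
\bar d\le C_1T^{-1/2},\qquad T|\Phi(r/t)-\Phi(r'/t)|\le C_1|r-r'|^{1/2}.
\end{equation}
The main weight is
$$A=r^{5/2}e^\psi,\qquad\psi=\lambda_tr+T\Phi(r/t)+4C_1\sqrt r,\qquad\lambda_t=\Big(1-\delta-\frac{\delta t}T\Big)\lambda .$$
Finally, let $p=\eta-kt$, $\Lambda=(k^2+p^2)^{1/2}$, and
$$\theta_0=\frac{|k|}\Lambda,\qquad\theta=\frac1t+\frac\kappa{\kappa+d}\cdot\frac{t+\kappa}{t+\kappa+|p|},\qquad Z=\{k\ne0,\ \Lambda\le M\}.$$
We call $Z$ the resonant region.

\begin{lem}\label{weights}
We have $M\le d\lesssim\min(r,t)$ and $\ell\le2M^{-1/2}$. The function $\psi$ is subadditive in $\kk$, and
\begin{gather}
\tfrac12\mu\le-\psi_t\le2\mu,\qquad|\nabla\psi|\lesssim\ell,\qquad|\pa_t\log\mu|\lesssim\kappa/d\le M^{-1/2}\mu,\label{W1}\\
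\psi\ge(1-3\delta)\lambda|\kk|,\qquad|\psi(\kk)-\psi(\kk')|\le(1-2\delta)\lambda|\kk-\kk'|+5C_1|\kk-\kk'|^{1/2},\label{W2}\\
\frac{|k|}{M+\Lambda}\lesssim\theta\lesssim\min\Big(1,\frac\kappa d\Big),\label{W3}\\
\kappa\theta\lesssim\mu^2,\qquad\nu\kappa\theta\lesssim\mu,\qquad\kappa^2\theta\lesssim\kappa\theta|k|+\mu^2.\label{W4}
\end{gather}
In particular $\theta_0\lesssim\theta$ outside $Z$, and $\theta_0\lesssim M\theta$ everywhere. On $Z$, the weights $\kappa,\mu,\nu$ lie between $C_M^{-1}$ and $C_M$.
\end{lem}

\begin{proof}
The bounds for $d$ and $\ell$ are clear. We compute
$$-\psi_t=\kappa\Big(\frac tT\delta\lambda+\frac Tt(d^{-1/2}-\bar d)\Big),\qquad\pa_r\psi=\lambda_t+\frac Tt(d^{-1/2}-\bar d)+\frac{2C_1}{\sqrt r}.$$
For large $T$ we have $\bar d\le\delta\lambda/2$. Also $|d'(\kappa)|\le\pi T$ and $1/t\lesssim\kappa/d$. This gives \eqref{W1}, and shows that $\psi$ increases with $r$. Estimate \eqref{W2} follows from \eqref{Holder}.

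If $r''\le r'$, then $\sqrt{r'}+\sqrt{r''}-\sqrt{r'+r''}\ge\frac12\sqrt{r''}$. By \eqref{Holder}, the term $T\Phi$ fails to be subadditive by at most $2C_1\sqrt{r''}$. So $\psi$ is subadditive in $r$, and hence in $\kk$.

The upper bound in \eqref{W3} follows from $1/t\lesssim\kappa/d$. The lower bound is trivial if $|p|\ge t|k|/2$. Otherwise $k\ne0$, $\kappa\approx|k|$ and $\big|r-t|k|\big|\lesssim M+\Lambda$. Then $\kappa+d\lesssim M+\Lambda$. Since also $\kappa+d\lesssim t+\kappa$, we get
$$(\kappa+d)\frac{t+\kappa+|p|}{t+\kappa}\lesssim M+\Lambda ,$$
as required. This argument also proves the assertion about $Z$.

By \eqref{W3} we have $\kappa\theta\lesssim\min(\kappa,\mu^2)$, which gives the first two parts of \eqref{W4}. For the third, use $\kappa\lesssim1+|k|+|p|/t$ in the second term of $\theta$. This yields
$$\kappa^2\theta\lesssim\kappa\theta|k|+\frac{\kappa^2}{\kappa+d}\Big(1+\frac\kappa t\Big)+\frac{\kappa^2}t\lesssim\kappa\theta|k|+\frac{\kappa^2}d ,$$
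and $\kappa^2/d\le\mu^2$.
\end{proof}

A weight $W$ is \emph{temperate} if $W(\kk)\lesssim\langle\kk-\kk'\rangle^CW(\kk')$. It is \emph{regular} if in addition $|\nabla\log W|\lesssim\ell$. Both classes are stable under sums, products and powers. Since $|\nabla r|+|\nabla d|\lesssim1$, the weights $r,\kappa,d,\ell,\mu,\chi,\nu$ and $-\psi_t$ are regular. The weight $\theta$ is temperate. We write
$$|\phi|_W=\|WA\widehat\phi\|_{L^2}.$$
An operator $L$ is said to be $O(W)$ if $\|W'L\phi\|_{L^2}\lesssim\|W'W\phi\|_{L^2}$ for every temperate $W'$.

A \emph{coefficient} is the sum of a constant and a function which is bounded in $\|\cdot\|_\beta$ for some fixed $\beta>1-2\delta$, uniformly in time. It is \emph{small} if the constant is zero and the bound is $C\eps$. Products and spatial derivatives of coefficients are coefficients.

\begin{lem}\label{coef}
Let $c$ be a coefficient, and let $W$ be a regular weight or $A$ times a regular weight. Then $WcW^{-1}=O(1)$ and $WcW^{-1}-c=O(\ell)$. Both bounds gain a factor $\eps$ if $c$ is small. If $c$ does not depend on the horizontal variable, then also $|c\phi|_{W'\theta_0^j}\lesssim|\phi|_{W'\theta_0^j}$ for temperate $W'$ and $j\ge1$.
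\end{lem}

\begin{proof}
Let $\mathbf l=\kk-\kk'$. By \eqref{W1}, \eqref{W2} and the mean value theorem,
$$\Big|\frac{W(\kk)}{W(\kk')}-1\Big|\lesssim\ell(\kk')\langle\mathbf l\rangle^C\exp\big((1-2\delta)\lambda|\mathbf l|+5C_1|\mathbf l|^{1/2}\big).$$
The factor depending on $\mathbf l$ is at most $Ce^{\beta\omega(\mathbf l)}$, whatever the power of $\langle\mathbf l\rangle$. Young's inequality gives the first assertions. For the last one, only $k=k'$ occurs, and $\theta_0(k,\eta)\le(1+|\eta-\eta'|)\theta_0(k,\eta')$.
\end{proof}

\section{Estimate of the Approximate Solution}\label{App}

Let the data \eqref{Cauchy} be admissible of size $\eps$. Put $R=\lambda^{-4}$, and let $\Pi$ be the projection onto the frequencies $|\kk|\le R$. We call a quantity \emph{negligible} if it is at most $C\eps\exp(-c\lambda^{-3})$ for some fixed $c>0$. This property survives multiplication by $T^C\exp(C\lambda^{-2})$. If $\|\phi\|_1\le T^C\eps$, then $\|(I-\Pi)\phi\|_\beta$ is negligible for each fixed $\beta<1$.

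\begin{lem}\label{approx}
Let $U=\Pi U_*$ and $V=V_0+U$. There is a map \eqref{ansatz} on $[T,2T]$ with
$$Y=\Pi Y,\qquad(Y,Y_t)(T)=\Pi(Y_*,\dot Y_*),\qquad h=\frac{\widetilde Y}{tm}+\frac H{t^2},$$
such that
\begin{equation}\label{top}
\|f\|_1\lesssim\eps T^{-2},\qquad\|\overline f\|_1\lesssim\eps T^{-5/2},\qquad\|h\|_1+\|h_t\|_1\lesssim\eps T^{-1}.
\end{equation}
For each fixed $\beta<1$,
\begin{equation}\label{sharp}
\sum_{j\le2}\big(\|\pa_t^jY\|_\beta+\|\pa_t^jH\|_\beta\big)+T^2\|g\|_\beta+T^3\|\overline f\|_\beta\lesssim\eps .
\end{equation}
The quantities $\pa_t^j\cE_1$ $(j\le2)$, $\cE_2$, $h(T)-h_*$ and $h_t(T)-\dot h_*$ are negligible in $\|\cdot\|_\beta$.
\end{lem}

\begin{proof}
Suppose that $Y,Y_t$ lie in the range of $\Pi$ and that
\begin{equation}\label{ball}
\|Y\|_1+\|Y_s\|_1+\|Y_t\|_1\le C\eps .
\end{equation}
Since $m=n_0(1+\pa_vU)$, multiplication by $1/m$ is bounded in $\|\cdot\|_\beta$ for all $\beta\le1$. On the range of $\Pi$, the operator $\Pi\cK$ has norm at most $C\eps+CR^2/T\le1/4$ in each of these norms. Define $H=H(t,Y)$ in the range of $\Pi$ by
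\begin{equation}\label{defH}
(I+\Pi\cK)H=-\Pi\big[t\cK(\widetilde Y/m)\big].
\end{equation}
By \eqref{cancel}, the right side does not contain $t$. We look for the force in the form
\begin{equation}\label{deff}
\Box Y=f=t^{-2}\Pi f_0+t^{-3}f_1,\qquad f_0=-\Gamma\widetilde Y/m^2,\qquad f_1=\Pi f_1 .
\end{equation}
Applying $\Box$ to $h$ gives
$$g=\frac{\widetilde f}{tm}-\frac{2\widetilde Y_t}{t^2m}+\frac{2\widetilde Y}{t^3m}+\Box(t^{-2}H).$$
In the last term we use the chain rule and substitute $Y_{tt}=\alpha^2Y_{ss}+f$. Thus
$$t^2g=g_0(t,Y,Y_t)+t^{-2}\cS'f_1,\qquad\cS'f_1=\widetilde{f_1}/m+t^{-1}(\pa_YH)f_1,$$
and $g_0$ contains no positive power of $t$. Define $f_1=f_1(t,Y,Y_t)$ by
\begin{equation}\label{deff1}
\big(I+\Pi\cK+t^{-2}\Pi\cS\cS'\big)f_1=-\Pi\big[t\cK f_0+\cS g_0+\Gamma\widetilde H/m\big].
\end{equation}
Here \eqref{cancel} applies to $t\cK f_0$, and the factor $t$ in $\cS$ is compensated by $h_s$.

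Each of $H$, $\pa_tH$, $\pa_t^2H$, $g_0$ and $f_1$ is obtained from $Y,Y_t$ by a fixed number of operations. These are sums, products, spatial derivatives, averages, $\pa_s^{-1}$, $\Pi$, multiplication by $1/t$, $1/m$, $n_0$ or $\gamma_0$, and the inverses of the operators in \eqref{defH} and \eqref{deff1}. Every term contains $Y$ or $Y_t$ as a factor. In $\|\cdot\|_1$ a derivative costs at most $CR$. So there is an absolute constant $C_*\ge2$ such that $\Pi\cS\cS'$ has norm $O(R^{C_*})$ on the range of $\Pi$, and the five functions have norm $O(R^{C_*}\eps)$. We fix $\delta_0=1/(8C_*)$, so that $R^{C_*}=T^{1/2}$. Then both inverses are bounded by $2$ for every $\beta\le1$. If $\beta<1$, we can instead pay for each derivative by lowering the index slightly, as in Lemma \ref{calc}. This bounds the five functions by $C\eps$.

Now \eqref{deff} is an ordinary differential equation in the range of $\Pi$. Since $\overline{f_0}=0$, estimates \eqref{top} and \eqref{sharp} hold as long as \eqref{ball} does. We have
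\begin{equation}\label{strings}
(\pa_t\mp\alpha\pa_s)(\widetilde Y_t\pm\alpha Y_s)=\widetilde f,\qquad\overline{Y_{tt}}=\overline f,\qquad\overline{Y_t}(T)=0 .
\end{equation}
So \eqref{top} implies that \eqref{ball} persists up to time $2T$.

By \eqref{defH}, $\Pi\cE_1=0$. Hence $\cE_1$ and its time derivatives are negligible. Replacing $\Pi f_0$ by $f_0$ in the first term of $\cE_2$ makes a negligible change. The resulting expression is annihilated by $\Pi$, by \eqref{deff1}. So $\cE_2$ is negligible too.

Finally, extend the data \eqref{Cauchy} affinely in time. By admissibility and \eqref{det}, the corresponding $\cE_1$ vanishes at $t=T$ together with its time derivative. (Its average is constant in $a$ and square integrable.) Applying $\Pi$ to all the data changes these two identities negligibly. Subtracting $\Pi\cE_1=0$, we find that $(I+\Pi\cK)\Pi(h_*-h(T))$ is negligible. Hence so is $h_*-h(T)$. The differentiated identities then give the same conclusion for $\dot h_*-h_t(T)$.
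\end{proof}

Add to this map a negligible function, affine in $t$, so that its Cauchy data become exactly \eqref{Cauchy}. Call the result $X_{\rm app}$, and let $J=\det\nabla X_{\rm app}$. The correction may be absorbed in $Y$ and $H$ without affecting \eqref{sharp}. It changes the Jacobian by a divergence. By \eqref{det} and \eqref{mom},
\begin{equation}\label{errors}
J-1=\nabla\cdot E_1,\qquad(\nabla X_{\rm app})^\top\mathbf a+\nabla q=E_2,\qquad\mathbf a=\Box X_{\rm app}+\rho_0(a)\ee_2,
\end{equation}
where $\pa_t^jE_1$ $(j\le2)$ and $E_2$ are negligible.

We now pass to the Eulerian coordinates $z=x-tV(y)$, $v=V(y)$. With $n=V'\circ V^{-1}$,
$$\nabla_{x,y}=(\pa_1,n\pa_2),\qquad\nabla_t=(\pa_1,\pa_2)=(\pa_z,\pa_v-t\pa_z).$$
Let $\Psi$ be the map $(s,V_0(a))\mapsto(z,v)$ induced by $X_{\rm app}$. The key point is that the oscillating part of $Y$ cancels in $\Psi$.

\begin{lem}\label{coords}
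We have $\|\Psi-\mathrm{id}\|_{1-\delta/2}\lesssim\eps$. The vector fields $\pa_t\pm\alpha\pa_s$ become commuting fields
$$D_\pm=\pa_t\pm\alpha\pa_z+\cT_\pm,\qquad\cT_\pm=\tau_\pm\cdot\nabla_{z,v}.$$
The matrix $\cM=-(\nabla_{x,y}\mathbf a)^\top$ has the form
\begin{equation}\label{M}
\cM=\gamma_0\,\ee_2\otimes\ee_2+\diag(t^{-1},1)\,\mathbf c\,\diag(t^{-1},1).
\end{equation}
The functions $n-n_0$, $t\tau_\pm$, $t\pa_t\tau_\pm$ and $\mathbf c$ are small coefficients.
\end{lem}

\begin{proof}
We use Lemma \ref{calc} finitely many times, each time lowering the index by a small fraction of $\delta$. By Cauchy's inequalities, the Taylor series of $V_0(a+h)-V_0(a)$ converges in our norms. So the substitution $a\mapsto a+\varsigma h$, $0\le\varsigma\le1$, is close to the identity in the variable $V_0(a)$. Taylor's formula and $tmh=\widetilde Y+mH/t$ give
\begin{align*}
\Psi^1&=s+\overline Y-\frac{mH}t-th^2\int_0^1(1-\varsigma)V''(a+\varsigma h)\,d\varsigma,\\
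\Psi^2&=V_0(a)+U+h\int_0^1V'(a+\varsigma h)\,d\varsigma .
\end{align*}
By \eqref{sharp} and \eqref{strings}, the function $\Psi-\mathrm{id}-(\overline Y(T),U)$ and its first two time derivatives are $O(\eps/T)$. The vector $(\overline Y(T),U)$ does not depend on $t$ or $s$. Since
$$\tau_\pm=\big[(\pa_t\pm\alpha\pa_s)(\Psi-\mathrm{id})\big]\circ\Psi^{-1},$$
the claims about $\tau_\pm$ follow. The bound for $n-n_0$ follows from the bound for $U$.

As $a=y-h$, we have
$$\cM\xi=-\xi^1\nabla_{x,y}f-\xi^2\nabla_{x,y}g+\xi^2\,\Gamma(a)(\ee_2-\nabla_{x,y}h).$$
Here $t^2f$, $t^2g$, $th$ and $\Gamma(a)-\gamma_0(v)$ are small coefficients, and only $\pa_y$ costs a factor $t$. This proves \eqref{M}.
\end{proof}

\section{Estimate of the Pressure}\label{Press}

In Sections \ref{Press}--\ref{Res}, $D_\pm$, $n=n(v)$ and $\cM$ are any objects with the properties stated in Lemma \ref{coords}. Let $N=\diag(1/n,1)$. Let $\PP$ be the orthogonal projection onto the fields with $\nabla_t\cdot\phi=0$. We study the linear problem
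\begin{equation}\label{lin}
D_+D_-\xi+\cM\xi+nN\qq=F,\qquad\nabla_t\cdot N\xi=0,\qquad\PP\qq=0 .
\end{equation}
Here $\qq=\nabla_tq$ and $nN\qq=\nabla_{x,y}q$. With time norms taken over $[T,2T]$, let
$$\|F\|_\cY=\|r^2e^\psi\widehat F\|_{L^2_tL^2},\qquad\|\xi\|_\cX=\sum_{j=0}^2\|r^{2-j}\pa_t^j\xi\|_\cY .$$
Elements of $\cX$ are required to satisfy $\xi(T)=\xi_t(T)=0$.

\begin{prop}\label{linear}
If $M$ is large, $T\ge T_0(M)$, and $\eps$ is small in terms of $M$, then every solution $(\xi,\qq)\in\cX\times\cY$ of \eqref{lin} satisfies $\|\xi\|_\cX+\|\qq\|_\cY\le T^C\|F\|_\cY$.
\end{prop}

Put $\zeta_\pm=D_\pm\xi$ and $\xi_\flat=N\xi$. We use the quantities
$$\cG=\sum_\pm|\zeta_\pm|_{\mu^{1/2}}+|\xi|_{\mu^{3/2}},\qquad\cZ=|\xi_\flat|_{1_Z}+|\pa_t\xi_\flat|_{1_Z}.$$
We first move the hydrostatic part of $\cM\xi$ into the pressure. Let
$$F_1=F-nN\,\PP(nN)^{-1}\cM\xi,\qquad\qq_1=\qq+(I-\PP)(nN)^{-1}\cM\xi .$$
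Since $D_+$ and $D_-$ commute,
\begin{equation}\label{first}
D_\mp\zeta_\pm+nN\qq_1=F_1,\qquad\PP\qq_1=0 .
\end{equation}

\begin{lem}\label{pressure}
There holds
$$|F_1|_{\mu^{-1/2}}+|\qq_1|_{\nu\mu^{-1/2}}\lesssim|F|_{\mu^{-1/2}}+(M^{-1/2}+C_M\eps)\cG+C_M\cZ .$$
\end{lem}

\begin{proof}
Let $w_\pm=(\pa_t\pm\alpha\pa_z)\xi=\zeta_\pm-\cT_\pm\xi$, and now write $\Box=\pa_t^2-\alpha^2\pa_z^2$. We apply the two factors of $\Box$ to the constraint. As $[\pa_t,\pa_2]=-\pa_z$,
\begin{equation}\label{null}
\nabla_t\cdot Nw_\pm=\pa_z\xi^2,\qquad\nabla_t\cdot N\Box\xi=\pa_z(w_+^2+w_-^2).
\end{equation}
The constraint and the first identity show that the vertical components are small:
\begin{equation}\label{vert}
|\widehat{\xi^2}|\le\theta_0|\widehat{\xi_\flat}|,\qquad|\widehat{w_\pm^2}|\lesssim\theta_0|\widehat{Nw_\pm}|+\theta_0^2|\widehat{\xi_\flat}| .
\end{equation}
For any field $\phi$ we have $|\widehat{\PP\phi}|\le|\widehat{\phi^1}|+\theta_0|\widehat{\phi^2}|$. We combine this with \eqref{M}, \eqref{vert} and Lemma \ref{coef}. In the terms containing $\mathbf c$ we use $t^{-1}+\theta_0\lesssim M\theta$. The result is
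$$|F_1-F|_{\mu^{-1/2}}\lesssim|\xi_\flat|_{\mu^{-1/2}\theta_0^2}+C_M\eps|\xi|_{\mu^{-1/2}\theta^2}\lesssim(M^{-1}+C_M\eps)\cG+C_M\cZ ,$$
because $\theta\lesssim M^{-1/2}\mu$.

Next, $D_+D_-\xi=\Box\xi+\cR$, where
\begin{equation}\label{R}
\cR=\cT_+w_-+\cT_-w_++\cT_+\cT_-\xi+\big((\pa_t+\alpha\pa_z)\tau_-\big)\cdot\nabla_{z,v}\xi .
\end{equation}
By \eqref{first} and \eqref{null},
$$\nabla_t\cdot\big(\diag(1/n,n)\qq_1\big)=\nabla_t\cdot N(F_1-\cR)-\pa_z(w_+^2+w_-^2).$$
Let $W=\nu\mu^{-1/2}$. Since $\ell\le2M^{-1/2}$, Lemma \ref{coef} allows us to apply (E) with the weight $WA$. Thus
\begin{equation}\label{ell}
|\qq_1|_W\lesssim|F_1|_W+|\cR^1|_{W\theta_0}+|\cR^2|_W+\sum_\pm|w_\pm^2|_{W\theta_0}.
\end{equation}

Put $W_1=W\kappa\theta$. By \eqref{W4}, $W_1\lesssim\min(\mu^{1/2},\mu^{3/2})$ and $|\xi|_{W_1\kappa}\lesssim|\pa_z\xi|_{W_1}+\cG$. On the other hand,
$$2\alpha\pa_z\xi=\zeta_+-\zeta_--(\cT_+-\cT_-)\xi ,$$
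and $A\cT_\pm A^{-1}=O(\eps\kappa)$. So $|\pa_z\xi|_{W_1}\lesssim\cG+\eps|\xi|_{W_1\kappa}$. For small $\eps$ we conclude that
\begin{equation}\label{W1bound}
|\xi|_{W_1}+|\xi|_{W_1\kappa}+|w_\pm|_{W_1}\lesssim\cG .
\end{equation}
The operators in \eqref{R} act on each component separately. So $\cR^2$ involves only $\xi^2$ and $w_\pm^2$, to which \eqref{vert} applies. It follows that $|\cR^1|_{W\theta_0}+|\cR^2|_W$ is at most $C_M\eps$ times the left side of \eqref{W1bound}.

For the last term of \eqref{ell}, we use \eqref{vert} and separate $Z$ from its complement:
$$|w_\pm^2|_{W\theta_0}\lesssim|w_\pm|_{W\theta}+|\xi|_{W\theta^2}+C_M\cZ\lesssim M^{-1/2}\cG+\eps|\xi|_{W_1}+C_M\cZ .$$
The lemma is proved.
\end{proof}

\section{Weighted Energy Estimate}\label{Energy}

Where $\mu\lesssim1$, Lemma \ref{pressure} shows that the ghost weight absorbs the pressure. Where $\mu$ is large, a factor $\nu$ is missing. We recover it by finding a combination of $\zeta_+$ and $\zeta_-$ which is divergence free up to terms of order zero.

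\begin{lem}\label{symm}
There are functions $c_\pm$ and a matrix of coefficients $\mathbf C$ such that $c_\pm-1$ and $\pa_tc_\pm$ are small coefficients, and
\begin{equation}\label{constraint}
\nabla_t\cdot\big(c_+N\zeta_++c_-N\zeta_--\mathbf C\xi\big)=0 .
\end{equation}
\end{lem}

\begin{proof}
We have $D_\pm=\pa_t+(b_\pm\pm\alpha)\pa_1+\tau_\pm^2\pa_2$, where $b_\pm=\tau_\pm^1+t\tau_\pm^2$ are small coefficients. Let
$$c_\pm=\frac{2(\alpha\mp b_\mp)}{2\alpha+b_+-b_-}.$$
Then $K=\frac12(c_+D_++c_-D_-)=\pa_t+b\pa_2$, where $tb$ is a small coefficient. In particular $\pa_1b$ and $\pa_2b$ are small coefficients. From $\nabla_t\cdot\xi_\flat=0$ we get
$$\nabla_t\cdot K\xi_\flat=\pa_1\xi^2+\pa_1b\,\pa_2\xi_\flat^1-\pa_2b\,\pa_1\xi_\flat^1=\nabla_t\cdot\big(\xi^2-\xi_\flat^1\pa_2b,\ \xi_\flat^1\pa_1b\big).$$
Since $K\xi_\flat=NK\xi+b(\pa_vN)\xi$, this is \eqref{constraint}.
\end{proof}

\begin{lem}\label{energy}
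There holds $\|\cG\|_{L^2_t}\lesssim\big\||F|_{\mu^{-1/2}}\big\|_{L^2_t}+C_M\|\cZ\|_{L^2_t}$.
\end{lem}

\begin{proof}
Let $u_\pm=A\zeta_\pm$. By \eqref{first} and Lemma \ref{coef},
\begin{equation}\label{ueq}
D_\mp u_\pm+|\psi_t|u_\pm=AF_1-\big(nN+O(\ell)\big)A\qq_1+O(\eps\mu)u_\pm .
\end{equation}
As $\xi\in\cX$, we have $u_\pm\in L^2_tH^{1/2}$ and $\pa_tu_\pm\in L^2_tH^{-1/2}$. This justifies the calculation below. The operators
$$\Sigma_\pm=1-\chi+\chi^{1/2}\,\frac{c_\pm}n\,\chi^{1/2}$$
are self-adjoint, bounded and uniformly positive. We take the inner product of \eqref{ueq} with $\Sigma_\pm u_\pm$.

By \eqref{W1}, $\pa_t\chi$ and $\pa_t\chi^{1/2}$ are $O(M^{-1/2}\mu)$. The commutators of $\cT_\mp$ with $\chi$ and $\chi^{1/2}$ are $O(\eps\mu)$. The function $D_\mp(c_\pm/n)$ is a small coefficient, and $\chi\le\mu$. Therefore $[D_\mp,\Sigma_\pm]=O((M^{-1/2}+\eps)\mu)$. Also $\nabla_{z,v}\cdot\tau_\mp=O(\eps/t)=O(\eps\mu)$. Conjugation by $|\psi_t|^{1/2}$ changes $\Sigma_\pm$ by $O(\ell)$, so that
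$$\operatorname{Re}\langle|\psi_t|u_\pm,\Sigma_\pm u_\pm\rangle\ge c\,|\zeta_\pm|_{\mu^{1/2}}^2$$
for large $M$.

For the pressure, Lemma \ref{coef} gives
$$nN\Sigma_\pm=(1-\chi)nN+\chi Ac_\pm NA^{-1}+O(\ell).$$
We sum over the two signs and use \eqref{constraint} and $\PP\qq_1=0$. The contribution of the pressure becomes, up to its sign,
$$\sum_\pm\big\langle O(1-\chi+\ell)u_\pm,A\qq_1\big\rangle+\langle\chi A\mathbf C\xi,A\qq_1\rangle .$$
Since $1-\chi+\ell=\nu$ and $\chi\le\mu\nu$, this is bounded by $C\cG|\qq_1|_{\nu\mu^{-1/2}}$. Integrating in time, we obtain
\begin{equation}\label{en1}
\sum_\pm\int_T^{2T}|\zeta_\pm|_{\mu^{1/2}}^2\,dt\lesssim\int_T^{2T}\cG\,\big(|F_1|_{\mu^{-1/2}}+|\qq_1|_{\nu\mu^{-1/2}}\big)\,dt .
\end{equation}
In the same way, $\Theta=\mu A\xi$ satisfies
$$D_+\Theta+|\psi_t|\Theta=\mu u_++O\big((M^{-1/2}+\eps)\mu\big)\Theta .$$
Its $L^2$ estimate gives $\int|\xi|_{\mu^{3/2}}^2dt\lesssim\int|\zeta_+|_{\mu^{1/2}}^2dt$. So the left side of \eqref{en1} controls $\|\cG\|_{L^2_t}^2$. We insert Lemma \ref{pressure} and absorb the term $(M^{-1/2}+C_M\eps)\cG$.
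\end{proof}

\section{Estimate in the Resonant Region}\label{Res}

We have not yet used (S), and any instability must be visible in $\cZ$. To estimate $\cZ$ we compare \eqref{lin} with the equation linearized at the steady state. Let $G_0=\diag(n_0,1/n_0)$.

\begin{lem}\label{resonant}
Let $\xi_\flat\in\cX$ be real, with $\nabla_t\cdot\xi_\flat=0$ and
\begin{equation}\label{L0}
\PP\Big(G_0\Box\xi_\flat+\frac{\gamma_0}{n_0}\xi_\flat^2\,\ee_2\Big)=\PP F_0 .
\end{equation}
Then $\|\cZ\|_{L^2_t}\le C_M\big\||F_0|_{W_*}\big\|_{L^2_t}$, where $W_*=\mu^{3/2}(1+\kappa)^{-4}$.
\end{lem}

\begin{proof}
The equation decouples in $k$. By reality it is enough to treat a fixed $k$ with $1\le k\le M$. Write $\widehat{\xi_\flat}=\ee\varphi$, where $\ee=(-p,k)/\Lambda$. Then \eqref{L0} reads
$$(\ee\cdot G_0\ee)(\varphi_{tt}+\alpha^2k^2\varphi)+\ee\cdot G_0(2\ee_t\varphi_t+\ee_{tt}\varphi)+\theta_0\frac{\gamma_0}{n_0}\theta_0\varphi=\ee\cdot\widehat{F_0}.$$
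The functions of $v$ act here by convolution, and $|\ee_t|+|\ee_{tt}|\lesssim\theta_0^2$. By (E), the operator $\ee\cdot G_0\ee$ is invertible for all weights with $|\pa_\eta\log W|\le\sigma_1$. Thus $\mathbf u=(\varphi_t,\alpha k\varphi)$ solves
\begin{equation}\label{ode}
\mathbf u_t=\mathcal J\mathbf u+\cB\mathbf u+\mathbf F,\qquad\|W\cB\mathbf u\|_{L^2}\lesssim\|W\theta_0\mathbf u\|_{L^2},\qquad\|W\mathbf F\|_{L^2}\lesssim\|W\widehat{F_0}\|_{L^2},
\end{equation}
for all such $W$. The matrix $\mathcal J$ is constant and skew-symmetric.

We first claim that the solutions with $\mathbf F=0$ satisfy
\begin{equation}\label{decay}
\|e^{\sigma_1p}\mathbf u(t)\|_{L^2}\le C_ke^{-c_k(t-t')}\|e^{\sigma_1p}\mathbf u(t')\|_{L^2},\qquad t\ge t',
\end{equation}
where $c_k>0$ and $C_k$ do not depend on $T$. We use the Gearhart--Pr\"uss theorem \cite{Pr}: a strongly continuous semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is uniformly bounded in the closed right half plane.

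In the variable $p$ the equation is autonomous. The inverse Fourier transform identifies $L^2(e^{2\sigma_1p}dp)$ with $L^2$ on the line $\operatorname{Im}v=-\sigma_1$. There the generator is $-ikv+\mathcal J+\cB$. Write the spectral parameter as $-ikc$, with $\operatorname{Im}c\ge0$. The matrix function
$$R_c=\big(ik(v-c)-\mathcal J\big)^{-1}$$
is bounded by $k^{-1}(\sigma_1+\operatorname{Im}c)^{-1}$ and tends to zero as $|v|\to\infty$. Since $\theta_0\to0$ as $|p|\to\infty$, the operator $\theta_0R_c$ is compact. Hence $\cB R_c$ is compact too.

If $I-\cB R_c$ had a kernel, the homogeneous equation would have a solution proportional to $e^{-ikct}$. For this solution $\Box$ acts as multiplication by $-k^2\mathcal A$, and $\xi_\flat=(i\phi',k\phi)$ with $\phi=\Lambda^{-1}\varphi\in H^1$. Taking the curl in \eqref{L0} gives exactly \eqref{ODE}, contrary to (S). So $I-\cB R_c$ is invertible, and its inverse is continuous in $c$.

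As $\operatorname{Im}c\to\infty$, the inverse tends to $I$. If $\operatorname{Im}c$ stays bounded and $|\operatorname{Re}c|\to\infty$, we translate $v$ by $\operatorname{Re}c$. The bounded operator $\cB\theta_0^{-1}$ then converges strongly to the one defined by $(n_\infty,\gamma_\infty)$. By compactness, $\cB R_c$ converges in norm, and the limit of $I-\cB R_c$ is invertible by the second part of (S). Thus the resolvent $R_c(I-\cB R_c)^{-1}$ is uniformly bounded, and \eqref{decay} follows.

The source $\mathbf F$ need not decay exponentially in $p$. We therefore pass through a model equation, as in the gluing of resolvent estimates \cite{DV}. Write $\mathbf u=\mathbf u_1+\mathbf u_2$, with zero data and
$$\pa_t\mathbf u_1=\mathcal J\mathbf u_1+\cB(1-1_Z)\mathbf u_1+\mathbf F,\qquad\pa_t\mathbf u_2=(\mathcal J+\cB)\mathbf u_2+\cB1_Z\mathbf u_1 .$$
For $\mathbf u_1$ we use the weight $A_1=A(M+\Lambda)^{-6}$. The weights $A_1\mu^{\pm1/2}$ are allowed in \eqref{ode} when $M$ is large. By \eqref{W3},
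$$(1-1_Z)\theta_0+|\pa_t\log(M+\Lambda)|\lesssim\frac k{M+\Lambda}\lesssim M^{-1/2}\mu .$$
These errors are absorbed by $|\psi_t|$. The $L^2$ estimate therefore gives
$$\|\mu^{1/2}A_1\mathbf u_1\|_{L^2_tL^2}\lesssim\|\mu^{-1/2}A_1\widehat{F_0}\|_{L^2_tL^2}\lesssim\|W_*A\widehat{F_0}\|_{L^2_tL^2}.$$
In the last step we used $\mu\gtrsim(M+\Lambda)^{-1}$ and $1+\kappa\lesssim M+\Lambda$. This bounds $\|1_ZA\mathbf u_1\|_{L^2_tL^2}$.

On $Z$ we have $|r-kt|\lesssim M$, and $\Phi(k)=0$. So $A$ is comparable there, up to a factor $C_M$, with
$$A_0(t)=t^{5/2}\exp\big(\lambda_tkt+4C_1\sqrt{kt}\big).$$
If $T$ is large in terms of $M$, then $A_0'/A_0\le c_k/2$. By \eqref{decay} and Duhamel's formula,
$$\|1_ZA\mathbf u_2(t)\|_{L^2}\le C_M\int_T^te^{-c_k(t-t')/2}\|1_ZA\mathbf u_1(t')\|_{L^2}\,dt' .$$
Young's inequality and summation over $k$ complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
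Multiply \eqref{lin} by $(nN)^{-1}$ and apply $\PP$. Since $(nN)^{-1}N^{-1}=\diag(n,1/n)$, we obtain \eqref{L0} with
$$F_0=(nN)^{-1}(F-\cR)+\mathbf c_1\Box\xi+\mathbf c_2\xi,\qquad\Box\xi=F_1-nN\qq_1-\cR ,$$
where $\mathbf c_1,\mathbf c_2$ are matrices of small coefficients. As $\mu\lesssim\kappa$,
$$W_*\lesssim\nu\mu^{-1/2},\qquad W_*\kappa\lesssim\mu^{1/2},\qquad W_*(1+\kappa)^2\lesssim\mu^{3/2}.$$
Hence $|\cR|_{W_*}\lesssim\eps\cG$. By Lemma \ref{pressure}, $|F_0|_{W_*}\lesssim|F|_{\mu^{-1/2}}+C_M\eps(\cG+\cZ)$. If $\eps$ is small in terms of $M$, Lemmas \ref{energy} and \ref{resonant} now give
$$\|\cG\|_{L^2_t}+\|\cZ\|_{L^2_t}\le C_M\big\||F|_{\mu^{-1/2}}\big\|_{L^2_t}.$$
We have $T^{-2}r\lesssim\mu\lesssim r$ and $\nu\gtrsim T^{-1}$. So $r^2\xi$, $r\zeta_\pm$ and $\qq_1$ are bounded in $\cY$ by $T^C\|F\|_\cY$. The same bound for $r\xi_t$, $\qq$ and $\xi_{tt}$ follows from the definitions and the equation.
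\end{proof}

\section{Nonlinear Estimate}\label{Non}

In this section we prove Proposition \ref{step}. We first check that \eqref{lin}, with the coefficients of Lemma \ref{coords}, is solvable for every $F\in\cY$. For $0\le\varsigma\le1$, replace $\Psi$, $n$, $\mathbf c$ by
$$\mathrm{id}+\varsigma(\Psi-\mathrm{id}),\qquad n_0+\varsigma(n-n_0),\qquad\varsigma\mathbf c .$$
The images of $\pa_t\pm\alpha\pa_s$ still commute and obey the same bounds. So Proposition \ref{linear} holds uniformly in $\varsigma$. The coefficients are continuous in $\varsigma$ with values in $L^2$, and by interpolation also in the norms of Lemma \ref{coef}. The operators $(\xi_\flat,\qq)\mapsto F$ thus form a continuous family between fixed Banach spaces.

At $\varsigma=0$, let $\widehat F$ have compact support. For $k=0$ the problem reduces to $\xi^2=0$ and $\xi^1_{tt}=F^1$. For $k\ne0$ it is the ordinary differential equation \eqref{ode} in $L^2(e^{2\sigma_1|\eta|}d\eta)$. The solution belongs to $\cX\times\cY$. Such $F$ are dense, and the range is closed. The method of continuity gives solvability at $\varsigma=1$. We denote the solution by $\xi=\mathcal L F$.

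We look for the exact solution in the form $X=X_{\rm app}+\xi\circ\Psi$ with $\xi\in\cX$. Then
$$\nabla X=(I+\nabla_{x,y}\xi)\nabla X_{\rm app},\qquad\Box X+\rho_0\ee_2=\mathbf a+D_+D_-\xi .$$
The vectors $(\nabla_{x,y}\xi)^\top\mathbf a$ and $\cM\xi$ differ by the gradient of $\xi\cdot\mathbf a$. By \eqref{errors}, system \eqref{Lag} is therefore equivalent to
\begin{equation}\label{nonlin}
\begin{cases}
D_+D_-\xi+\cM\xi+nN\qq=E_4-(\nabla_{x,y}\xi)^\top D_+D_-\xi,\\
\nabla_t\cdot N\xi=\dfrac{1-J}{nJ}-(\xi^1_z\xi^2_v-\xi^1_v\xi^2_z),
\end{cases}
\end{equation}
with $\qq=\nabla_tq$ and $E_4=-(\nabla X_{\rm app})^{-\top}E_2$. Since $nJ=\det\nabla_{s,a}\Psi$, the Piola identity gives
$$\frac{1-J}{nJ}=\nabla_{z,v}\cdot E_3,\qquad E_3=-\frac{(\nabla_{s,a}\Psi)E_1}{nJ}.$$
As functions of $(z,v)$, $E_4$ and $\pa_t^jE_3$ $(j\le2)$ are negligible in $\|\cdot\|_{1-\delta}$. By \eqref{W2}, this norm dominates the one with weight $r^4e^\psi$, up to a factor $C_M$. Put
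$$w(\xi)=N^{-1}\nabla_t(\nabla_t\cdot\nabla_t)^{-1}\big(\nabla_{z,v}\cdot E_3-\xi^1_z\xi^2_v+\xi^1_v\xi^2_z\big).$$
Then \eqref{nonlin} follows from the fixed point equation
\begin{equation}\label{fix}
\xi=w(\xi)+\mathcal L\Big(E_4-(\nabla_{x,y}\xi)^\top D_+D_-\xi-(D_+D_-+\cM)w(\xi)\Big).
\end{equation}

The symbol of $\nabla_t(\nabla_t\cdot\nabla_t)^{-1}$ and its first two time derivatives are bounded by $C/\Lambda\le CT/|\kk|$. Also $J-1$ and $J_t$ vanish at $t=T$, by admissibility. So $w(0)$ belongs to $\cX$ and is negligible there.

The quadratic part of $w$ loses no derivative, because it comes from a Jacobian. Indeed,
$$|\kk'\wedge\kk''|\le|\kk'+\kk''|\min(|\kk'|,|\kk''|),$$
so its symbol is bounded by $CT\min(r(\kk'),r(\kk''))$. Consequently, in $r^{2-j}\pa_t^j(w(\xi)-w(0))$ the derivatives can be distributed so that one factor carries at most two space-time derivatives and the other at most one. The same is true of $(\nabla_{x,y}\xi)^\top D_+D_-\xi$. The weight $r^2e^\psi$ defines an algebra, as $\psi$ is subadditive. Since $\psi$ decreases in time and the Cauchy data vanish,
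\begin{equation}\label{Linf}
\sup_t\big(\|r^3e^\psi\widehat\xi\|_{L^2}+\|r^2e^\psi\widehat{\xi_t}\|_{L^2}\big)\lesssim T^{1/2}\|\xi\|_\cX .
\end{equation}
Hence the right side of \eqref{fix} is the sum of a negligible element of $\cX$ and a quadratic map of norm at most $T^C$. The contraction principle gives a solution which is negligible in $\cX$. We have solved \eqref{Lag} on $[T,2T]$ with the prescribed data.

It remains to return to the norms $\|\cdot\|_\beta$. For every $c>0$,
\begin{equation}\label{young}
|\kk|^{2/3}\le c\lambda|\kk|+C_c\lambda^{-2}.
\end{equation}
By \eqref{W2}, \eqref{Linf} and \eqref{young}, $\xi$ and $\xi_t$ are negligible in $\|\cdot\|_{1-4\delta}$. By Lemma \ref{calc}, $\xi\circ\Psi$ and its time derivative are negligible in $\|\cdot\|_{1-5\delta}$, together with their first spatial derivatives. Passing from $T$ to $2T$ replaces $\lambda$ by $(1-6\delta)\lambda$. So, by \eqref{young} again, these functions are negligible in the norm $\|\cdot\|_1$ of the next interval. The same applies to the correction made after Lemma \ref{approx}.

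Up to negligible terms, the data at time $2T$ are therefore those of the map in Lemma \ref{approx}. For that map, the new $U_*$, $\overline{Y_*}$ and $\dot Y_*\pm\alpha\pa_sY_*$ are the values at $t=2T$ of
$$U+\overline{Y_t},\qquad\overline Y-t\overline{Y_t},\qquad\widetilde Y_t\pm\alpha Y_s .$$
The norm $\|\cdot\|_1$ is not increased by $\Pi$, by translations, or by decreasing $\lambda$. By \eqref{top} and \eqref{strings}, the first sum in \eqref{size} is thus at most
$$\eps+C\eps\big(RT^{-3/2}+T^{-1/2}+T^{-1}\big)\le(1+CT^{-1/2})\eps .$$
The second sum is $O(\eps/T)$ by \eqref{top}. The remaining assertions of Proposition \ref{step} follow from \eqref{top}, \eqref{sharp} and the formula for $\Psi^1$ in Lemma \ref{coords}. This completes the proof of Proposition \ref{step} and of Theorem \ref{main}.

\section*{Appendix A}

Here we prove Theorem \ref{strong}. Constant profiles also satisfy (H), so it is enough to verify the first part of (S). Suppose that it fails along a sequence with $|\alpha|\to\infty$. Work on the line $\operatorname{Im}v=-\sigma$, with $\sigma=\sigma_0/2$, and normalize the solutions by $\|\phi'\|_{L^2}^2+k^2\|\phi\|_{L^2}^2=1$. Equation \eqref{ODE} reads
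$$-(n_0\phi')'+\frac{k^2}{n_0}\phi=n_0b\,\phi'+\frac{\gamma_0}{n_0\mathcal A}\phi,\qquad b=\frac1{v-c-\alpha}+\frac1{v-c+\alpha}.$$
On this line $|\mathcal A|\ge\sigma|\alpha|$, and the real parts of $n_0^{\pm1}$ are bounded below. Multiplying by $\bar\phi$ and integrating, we find that $\|b\phi\|_{L^2}\gtrsim1$ for large $|\alpha|$. Since
$$\|b\phi\|_{L^2}\le\frac2{k(\sigma+\operatorname{Im}c)},$$
both $k$ and $\operatorname{Im}c$ stay bounded. Moreover, a fixed amount of the $L^2$ norm of $\phi$ lies in an interval of fixed length centered at one of the points $\operatorname{Re}c\pm\alpha$.

Translate this point to the origin and pass to a subsequence. By Rellich's theorem we obtain a nonzero $\phi\in H^1$ on the line, with
\begin{equation}\tag{A.1}
\big(n_*(v-c_*)\phi'\big)'=\frac{k^2(v-c_*)}{n_*}\phi,\qquad c_*\in i[0,\infty).
\end{equation}
Here $n_*$ is a real translate of $n_0$ or the constant $n_\infty$. The solution continues to the real axis, except possibly at $c_*$, and it is in $H^1$ near $\pm\infty$ there. On the real axis $n_*>0$, and $Q=n_*(v-c_*)\phi'\bar\phi$ satisfies
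$$Q'=(v-c_*)\Big(n_*|\phi'|^2+\frac{k^2}{n_*}|\phi|^2\Big).$$
As $\phi'\bar\phi$ is integrable at infinity, $Q$ tends to zero along some sequences $v\to\pm\infty$.

If $\operatorname{Im}c_*>0$, integration of $\operatorname{Im}Q'$ gives $\phi=0$. If $c_*=0$, then $\operatorname{Im}Q=0$ on both half lines. The origin is a regular singular point of (A.1) with double exponent zero. So
$$\phi=\phi_1+C\phi_0\log v,$$
where $\phi_0,\phi_1$ are holomorphic near zero, $\phi_0(0)=1$, and the logarithm is continued through the lower half plane. The jump of $\operatorname{Im}Q$ at the origin has modulus $\pi n_*(0)|C|^2$. Hence $C=0$ and $Q(0)=0$. Integrating $Q'$ over $(0,\infty)$, we again get $\phi=0$. This contradiction proves Theorem \ref{strong}.

\end{document}
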